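\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fr}[2]{\mathsf{#1}|\mathsf{#2}}
\newcommand{\mv}[1]{\overset{\mathsf{#1}}{\longleftrightarrow}}

\title[Zariski Pairs in Every Dimension]{Classification of the Sizes of Zariski Pairs of Hyperplane Arrangements}
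\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Zariski pair consists of two lattice isomorphic arrangements whose complements are not homeomorphic. Ye proved that there is none with at most 9 lines. We determine all $d$ and $n$ for which there is a Zariski pair of essential arrangements of $n$ hyperplanes in $\CP^d$. Such a pair exists exactly when $d\geq 2$ and $n\geq N(d)$, where $N(2)=10$, $N(3)=8$, $N(4)=9$, $N(5)=10$, and $N(d)=d+4$ for $d\geq 6$. In particular, there is a Zariski pair of 8 planes in $\CP^3$, and 8 is the minimum over all dimensions. The proofs use the intersection form of the universal abelian cover and need no computer.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A=\{H_1,\dots,H_n\}$ be an \emph{arrangement} of hyperplanes in $\CP^d$. We write $M(\A)$ for the complement of their union and $L(\A)$ for the \emph{intersection lattice}. The arrangement is \emph{essential} if $H_1\cap\dots\cap H_n=\emptyset$. Any other complement is the product of an essential one with an affine space. Two arrangements in $\CP^d$ are \emph{lattice isomorphic} if some bijection between them preserves the dimensions of all intersections. As in \cite{Ye}, lattice isomorphic arrangements form a \emph{Zariski pair} if their complements are not homeomorphic.

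Most work on Zariski pairs concerns lines. Jiang and Yau \cite{JY} showed that the complement of a line arrangement determines its lattice. Rybnikov \cite{Ry} disproved the converse with 13 lines. Artal, Carmona, Cogolludo and Marco \cite{ACCM} extended the Falk--Sturmfels arrangements to two lattice isomorphic arrangements of 11 lines with different embeddings, and Guerville-Ball\'e \cite{GB} found a pair of 11 lines with different fundamental groups. In the other direction, Nazir and Yoshinaga \cite{NY} excluded Zariski pairs of at most 8 lines, and Ye \cite{Ye} excluded 9 lines by classifying the moduli spaces. The classifications \cite{ATY, ACTY} for 10 lines left a list of candidates.

In arbitrary dimension, Gallet and Saini \cite{GS} showed that the lattice determines the complement for at most 7 hyperplanes. For 8 planes in $\CP^3$, Corey and Luber \cite[Proposition 5.3]{CL} found disconnected moduli spaces. This leads to the following question: for which $d$ and $n$ does the conclusion of Ye's theorem hold?

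In this paper we answer the question completely (Theorem \ref{thm:main}). A Zariski pair of essential arrangements of $n$ hyperplanes in $\CP^d$ exists if and only if $d\geq2$ and $n\geq N(d)$, where
\begin{equation}\label{eq:N}
\begin{array}{c|ccccc}
d&2&3&4&5&\geq 6\\ \hline
N(d)&10&8&9&10&d+4
\end{array}
\end{equation}
So, apart from the elementary cases $d\leq 1$ and $n\leq d+3$, the lattice always determines the complement only in the range of Ye's theorem and of its Gale dual.

Our smallest pair consists of two conjugate arrangements of 8 planes over $\mathbb{Q}(\sqrt5)$. Arrangements of this kind are known from the study of double octic Calabi--Yau threefolds; see \cite{CSS} and arrangement No.~453 in \cite{CK}. What is new here is their topological inequivalence. They have abelian fundamental groups, and we separate them by the intersection form with coefficients in a group ring over $\F_5$. This form and the behavior of its poles go back to Kita--Yoshida \cite{KY} and Cho--Matsumoto \cite{CM}. Shimada \cite{Sh} used ordinary intersection forms to separate conjugate varieties. The moves in Section \ref{sec:pent} are among the standard relations between cross ratios in a matroid, as in \cite{GRS}.

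In Section \ref{sec:forms} we show that an isometry of intersection forms passes to restrictions and sub-arrangements. In Section \ref{sec:pent} we derive an obstruction from a line carrying a regular pentagon. In Section \ref{sec:class} we construct the pairs and prove the classification.

\section{Intersection forms of arrangements}\label{sec:forms}

In this section and the next, an arrangement is an essential family $\A=(H_e)_{e\in E}$ of hyperplanes $H_e=\{\alpha_e=0\}$ in $\CP^d$, where repetitions are allowed. Matroid terms \cite{Ox} refer to the linear forms $\alpha_e$; in particular, flats are subsets of $E$. We write $\A|S$ and $\A/S$ for matroid restriction and contraction. If $S$ spans, $\A|S$ is the sub-arrangement indexed by $S$. If $S$ is a flat, $\A/S$ is the arrangement indexed by $E\setminus S$ that is cut on $\bigcap_{e\in S}H_e$. We call $\A$ \emph{irreducible} if its matroid is connected.

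Crapo's invariant \cite{Cr} satisfies $\beta(\A)=(-1)^d\chi(M(\A))$. It vanishes for a matroid with a loop. For matroids with at least two elements it is invariant under duality, and it is nonzero exactly for the connected ones. For $\emptyset\neq S\subsetneq E$ and $S^c=E\setminus S$, put
\[m(S)=\beta(\A|S)\,\beta(\A/S)+\beta(\A|S^c)\,\beta(\A/S^c).\]
If $\A$ is irreducible, then $m(\{e\})=\beta(\A/e)$.

The forms $\alpha_e$ map $M=M(\A)$ to the torus $(\C^*)^E/\C^*$. The fundamental group of this torus is generated by classes $v_e$ with the single relation $\sum v_e=0$. Its group ring over $\F_5$ is the Laurent polynomial ring
\[\Lambda_E=\F_5[t_e^{\pm1}:e\in E]\Big/\Big(\prod_{e\in E}t_e-1\Big).\]
Let $K_E$ be the fraction field, let $\bar t_e=t_e^{-1}$, and let $t_S=\prod_{e\in S}t_e$. Setting $t_e=1$ for $e\notin S$ makes $\Lambda_S$ a quotient of $\Lambda_E$. For $\emptyset\ne S\subsetneq E$ the ideal $(t_S-1)$ is prime, and the only nonempty proper subsets $F$ with $t_F-1\in (t_S-1)$ are $S$ and $S^c$.

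For a $\Lambda_E$-algebra $R$, \emph{cohomology with coefficients in $R$ will always mean cohomology of the tautological rank one local system pulled back from the torus}. Since $M$ is homotopy equivalent to a finite $d$-dimensional complex, $H^d(M;R)=H^d(M;\Lambda_E)\otimes R$. The cohomology at infinity $H^i_\infty(M;R)$ is the direct limit of $H^i(M\setminus C;R)$ over compact sets $C$. It fits into the exact sequence
\[\cdots\to H^i_c(M;R)\to H^i(M;R)\to H^i_\infty(M;R)\to\cdots.\]

\begin{lemma}\label{lem:inf}
Let $\OO$ be the localization of $\Lambda_E$ at a prime $\p$ of height at most one. Then $H^i_\infty(M;\OO)=0$ for $i\neq d$, and $H^d_\infty(M;\OO)$ is a vector space over the residue field $k$. Its dimension is $m(S)$ if $\p=(t_S-1)$ with $\emptyset\neq S\subsetneq E$, and is zero if $\p$ is not of this form.
\end{lemma}

\begin{proof}
Blow up all intersections of hyperplanes in order of increasing dimension \cite{DP}. This gives a compactification $j:M\to Z$ with a normal crossing boundary. There is one boundary divisor $Z_F$ for each nonempty proper flat $F$, with monodromy $t_F$. Two divisors meet only if their flats are comparable. The part of $Z_F$ lying on no other divisor is $Z_F^\circ\cong M(\A|F)\times M(\A/F)$, where $\A|F$ is made essential.

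The groups in question are the cohomology of $Rj_*\OO$ restricted to $Z\setminus M$. This complex has zero stalks on $Z_F$ whenever $t_F-1$ is a unit. So we may assume $\p=(t_S-1)$, and only the flats $F\in\{S,S^c\}$ contribute. Their divisors are disjoint, and each contributes $H^{i-1}_c(Z_F^\circ;k)$ in degree $i$. Over $k$, the monodromy around each boundary divisor of $Z_F^\circ$ is nontrivial. Hence the ordinary and compactly supported cohomology of $Z_F^\circ$ agree. As $Z_F^\circ$ is smooth and affine, they are concentrated in degree $d-1$, with dimension $|\chi(Z_F^\circ)|=\beta(\A|F)\beta(\A/F)$.
\end{proof}

The case $\p=0$ gives $H^*_c(M;K_E)=H^*(M;K_E)$, so both are concentrated in degree $d$. By Poincar\'e duality, the space $V(\A)=H^d(M;K_E)$ carries a nondegenerate $(-1)^d$-hermitian form
\[\langle x,y\rangle=\int_M x\cup\bar y .\]

\begin{Def}
Let $D(\A)$ be the image of $H^d(M;\Lambda_E)$ in $V(\A)$. If $\A^+$ and $\A^-$ have the same matroid on $E$, an \emph{isometry} $D(\A^+)\to D(\A^-)$ is a $\Lambda_E$-linear bijection that preserves the form up to a global sign.
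\end{Def}

For a lattice $\Gamma\subset V(\A)$ over a localization $\OO$ of $\Lambda_E$ that is stable under the bar, we write $\Gamma^\#=\{x:\langle x,\Gamma\rangle\subset\OO\}$.

\begin{lemma}\label{lem:del}
Let $S\subset E$ span, and let $\OO$ be the localization of $\Lambda_E$ at the kernel of $\Lambda_E\to\Lambda_S$.
\begin{enumerate}
\item The module $H^d(M;\OO)$ is free, so it equals $D_\OO=D(\A)\otimes\OO$. Moreover $H^d_c(M;\OO)=D_\OO^\#\subset D_\OO$.
\item Restriction embeds $V(\A|S)$ in $H^d(M;K_S)=D(\A)\otimes K_S$ as the image of $D_\OO^\#$. The form on $V(\A|S)$ is the reduction of the form on $D_\OO^\#$.
\end{enumerate}
Consequently, an isometry $g:D(\A^+)\to D(\A^-)$ induces a bijection $g_S:V(\A^+|S)\to V(\A^-|S)$ that preserves the form up to sign.
\end{lemma}

\begin{proof}
We claim that $H^i(M;K_S)=0$ for $i<d$, and that $V(\A|S)\to H^d(M;K_S)$ is injective. This holds for $\A=\A|S$ and for $d=0$. Add the remaining hyperplanes one at a time. Each has trivial monodromy, and $S$ cuts an essential arrangement on it. The Gysin sequence and induction on $d$ prove the claim.

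The residue field of $\OO$ is $K_S$. By the claim and Poincar\'e duality, the ordinary and the compactly supported cochain complexes over $\OO$ are each equivalent to a free module in degree $d$. The pairing of these two modules is perfect, since it is perfect over $K_S$. This proves (1). Over $K_S$, the natural map factors as
\[H^d_c(M;K_S)\to V(\A|S)\to H^d(M;K_S).\]
The first arrow is adjoint to the second, so it is onto. This proves (2).
\end{proof}

\begin{lemma}\label{lem:res}
Assume that $H_e$ is not repeated and that $E\setminus e$ spans. The residue along $H_e$ induces a surjection $\rho_e:D(\A)\to D(\A/e)$. For $x,y\in D(\A)$, the element $(t_e-1)\langle x,y\rangle$ is regular at the prime $(t_e-1)$, and
\begin{equation}\label{eq:res}
(t_e-1)\langle x,y\rangle\big|_{t_e=1}=\varepsilon\,\langle\rho_ex,\rho_ey\rangle
\end{equation}
with a sign $\varepsilon$ depending only on $d$. Consequently, an isometry $g:D(\A^+)\to D(\A^-)$ induces an isometry $g/e:D(\A^+/e)\to D(\A^-/e)$.
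\end{lemma}

\begin{proof}
Put $\pi=t_e-1$, $\OO=(\Lambda_E)_{(\pi)}$ and $k=K_{E\setminus e}$. Reduction modulo $\pi$, followed by the Gysin residue, gives
\[\rho_e:H^d(M;\Lambda_E)\to H^{d-1}(M(\A/e);\Lambda_{E\setminus e}).\]
This map is onto, because the complement of the other hyperplanes has no cohomology in degree $d+1$.

Let $\overline M$ be the real oriented blow-up of $Z$ along its boundary divisors. The part of $\partial\overline M$ over $Z_{\{e\}}$ is $N\times S^1$, where $N$ is compact with interior $M(\A/e)$. Our coefficients are acyclic on the fibers over all other divisors. So, over $\OO$ or $k$,
\[H^*(\partial\overline M)=H^*(N\times S^1)=H^*(N\times S^1,\partial N\times S^1).\]
Over $\OO$, the cochain complex of $N$ is equivalent to a free module in degree $d-1$, and that of $S^1$ is $\OO\xrightarrow{\pi}\OO$. Let $u$ be the orientation class of $S^1$. The K\"unneth formula gives
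\[H^{d-1}(\partial\overline M;k)=V(\A/e)\times 1,\qquad H^d(\partial\overline M;\OO)=H^d(\partial\overline M;k)=V(\A/e)\times u.\]
The Bockstein map sends $z\times1$ to $\pm z\times u$, and a class $x\in H^d(M;\Lambda_E)$ restricts to $\pm\rho_ex\times u$.

Represent $x$ by a cocycle, and choose a cochain $w$ over $\OO$ on $\overline M$ with $\pi x=\delta w$ on the boundary. Modulo $\pi$, the restriction of $w$ to the boundary is a cocycle whose Bockstein is the restriction of $x$. It therefore represents $\pm\rho_ex\times1$. Now $\pi\langle x,y\rangle=\int(\pi x-\delta w)\cup\bar y$ lies in $\OO$. By Stokes' formula, its reduction is
\[\pm\int_{\partial\overline M}w\cup\bar y=\pm\langle\rho_ex,\rho_ey\rangle.\]
This proves \eqref{eq:res}.

The form on $V(\A/e)$ is nondegenerate. Hence $\rho_ex$ vanishes in $V(\A/e)$ if and only if $\langle x,y\rangle\in\OO$ for all $y$. So $\rho_e$ descends to $D(\A)$, and isometries preserve its kernel. The induced map is an isometry by \eqref{eq:res}.
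\end{proof}

\section{Pentagonal pairs}\label{sec:pent}

\subsection{Points on a line}

Let $\B$ be an arrangement in $\CP^1$, indexed by $E$, with distinct points $p_1,\dots,p_k$, where $k\geq4$. Write $\Lambda=\Lambda_E$, let $I$ be its augmentation ideal, and let $\tau_i$ be the monodromy at $p_i$. Then
\begin{equation}\label{eq:pres}
H^1(M(\B);\Lambda)=\Lambda^{k-1}/\Lambda\cdot(\tau_1-1,\dots,\tau_{k-1}-1).
\end{equation}
The entries of the relation form a regular sequence of length at least 3. By the Koszul complex, this module is the kernel of a map of free modules. So it is reflexive and equals $D(\B)$. Repeating a point only extends the scalars of the module and its form.

If $S\subset E$ represents at least four distinct points, the Gysin sequence embeds $D(\B|S)$ in $D(\B)\otimes\Lambda_S$ with a free quotient. So the map $g_S$ of Lemma \ref{lem:del} is an isometry $D(\B^+|S)\to D(\B^-|S)$.

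A M\"obius map that carries $\B$ to another arrangement, up to a relabeling, induces a semilinear isomorphism of their modules. It respects the forms and is unique up to a monomial factor. We can thus \emph{transport} an isometry along two M\"obius maps, one for each sign, that induce the same relabeling.

\begin{Def}
Two isometries $g,g':D(\B^+)\to D(\B^-)$ are \emph{close}, written $g\approx g'$, if there is $\lambda\in\Lambda\setminus I$ such that $g'-\lambda g$ takes values in $I^3D(\B^-)$.
\end{Def}

This equivalence relation is preserved by transport and by $g\mapsto g_S$.

\begin{lemma}\label{lem:close}
Let $g,g':D(\B^+)\to D(\B^-)$ be isometries.
\begin{enumerate}
\item Suppose that any four of the points $p_i$ are represented by some set $Q$ of four indices with $g_Q\approx g'_Q$. Then $g\approx g'$.
\item Suppose that $k=4$ and $|E|=5$, and let $Q,Q'$ be the two sets of four indices that represent all the points. Then $g_Q\approx g_{Q'}$ after the evident relabeling.
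\item Suppose that $k=|E|=4$. Then $g$ is close to its transport along the M\"obius involutions that realize a double transposition $\kappa$ of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first compute the leading term of the form. For the $I$-adic filtration, $\gr\Lambda$ is a polynomial ring, and the bar acts by $(-1)^\nu$ in degree $\nu$. Let $a_i$ be the class of $\tau_i-1$. The only linear relation between these classes is $\sum a_i=0$. The residues $\rho_i$ at the points $p_i$ identify $D/ID$, where $D=D(\B^+)$, with
\[W=\Big\{x\in\F_5^k:\sum x_i=0\Big\}.\]
By \eqref{eq:pres}, $\gr D$ is the quotient of $W\otimes\gr\Lambda$ by the vector $a=(a_1,\dots,a_k)$. It is torsion free and carries the nondegenerate bilinear form
\[b(x,y)=\sum_i x_iy_i/a_i.\]
Lift the residues of $x,y\in D$ to $\Lambda$. By Lemmas \ref{lem:inf} and \ref{lem:res}, applied before points are repeated, the difference
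\[\langle x,y\rangle-\varepsilon\sum_i\frac{\rho_i(x)\,\overline{\rho_i(y)}}{\tau_i-1}\]
has no pole, so it lies in $\Lambda$. Thus, for $x\in I^\mu D$ and $y\in I^\nu D$, the element $\langle x,y\rangle$ has order at least $\mu+\nu-1$. Its term of this order is $\varepsilon(-1)^\nu b$, evaluated on the classes of $x$ and $y$.

Next we analyze an isometry $u$ of $D$ to itself, one degree at a time. Let $w_1,\dots,w_k$ be the standard basis of $\F_5^k$.

\emph{Degree $0$.} The reduction $U\in GL(W)$ of $u$ preserves $b$ up to sign. The functions $1/a_i$ are linearly independent over $\F_5$, so $(Ux)_i(Uy)_i=\pm x_iy_i$ for all $i$. Hence $U$ multiplies each coordinate by a constant, and these constants agree because $U$ preserves $W$. After dividing $u$ by a constant, we have $u\equiv1\pmod I$, and $u$ preserves the form exactly.

Suppose now that $u\equiv1\pmod{I^\nu}$ with $\nu\in\{1,2\}$. Let $U$ be the endomorphism of degree $\nu$ of $\gr D$ induced by $u-1$. The terms of order $\nu-1$ in $\langle ux,uy\rangle-\langle x,y\rangle=0$ show that
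\[\Theta(x,y)=b(Ux,y),\qquad x,y\in W,\]
is symmetric for $\nu=1$ and skew for $\nu=2$. We attach to $U$ constants $c_U(i,j,l,m)\in\F_5$, for distinct $i,j,l,m$.

\emph{Degree $1$.} Put $c_U(i,j,l,m)=\Theta(w_i-w_j,w_l-w_m)$. This function can have poles only along $a_l$ and $a_m$ and, by symmetry, only along $a_i$ and $a_j$. Having degree zero, it is a constant. It vanishes if $U$ is a scalar.

Conversely, suppose that all these constants vanish, and let $z=U(w_i-w_j)$. Then $z_l/a_l$ is independent of $l\neq i,j$, so $z$ is proportional to $w_i-w_j$ modulo $a$ over the fraction field. Thus all $w_i-w_j$ are eigenvectors. Since $k\geq 4$, the vectors $w_i-w_j$ and $w_j-w_l$ are independent modulo $a$, and their sum is again an eigenvector. So $U$ is a scalar. This scalar preserves $\gr D$, so it is a linear form. Every linear form is the class of $t-1$ for some monomial $t$. After dividing $u$ by this monomial, we have $u\equiv1\pmod{I^2}$.

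\emph{Degree $2$.} Skewness gives $(Ux)_iy_i\equiv-(Uy)_ix_i\pmod{a_i}$, which forces $(Ux)_i\equiv0\pmod{a_i}$. So $\Theta(x,y)$ is a linear form. View the $a_i$ as the coordinate functions on $W$, and let $s_1,s_2,\dots$ be a basis of a complement to their span in $I/I^2$. Write
\[\Theta(x,y)=\theta(a,x,y)+\sum_h s_h\Theta_h(x,y),\]
where $\theta$ and the $\Theta_h$ are constant multilinear forms on $W$. Since $a=0$ in $\gr D$, we have $\Theta(a,y)=0$. Hence all $\Theta_h$ vanish and $\theta$ is alternating. Put
\[c_U(i,j,l,m)=\theta(w_j-w_i,\,w_l-w_i,\,w_m-w_i).\]
If all these constants vanish, then $\theta=0$, so $U=0$ and $u\equiv1\pmod{I^3}$. They do vanish if $U$ is a scalar, because $\Theta$ is then both symmetric and skew.

In both degrees, $c_U(i,j,l,m)$ is linear in $U$ and invariant under double transpositions of its arguments. It is also unchanged when $u$ is replaced by $u_Q$, where $Q$ represents $p_i,p_j,p_l,p_m$. Indeed, $D(\B^+|Q)$ is a direct summand of $D\otimes\Lambda_Q$. So the leading term of $u_Q-1$ is obtained from $U$ by setting the variables outside $Q$ to zero and restricting to vectors supported on these four points.

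To prove (1), apply this analysis to $u=g^{-1}g'$. By hypothesis the constants vanish in degree 1, and then in degree 2. So $u\approx1$.

For (2), the module $D(\B^\pm)$ is obtained from $D(\B^\pm|Q)$ by extension of scalars. Let $g'$ be the extension of $g_Q$. Both $g'_Q$ and $g'_{Q'}$ equal $g_Q$, up to the relabeling. By (1) we have $g\approx g'$, and so $g_{Q'}\approx g'_{Q'}$.

For (3), let $u=g^{-1}\kappa g\kappa^{-1}$. Since $\kappa^2$ acts by a monomial, $u\cdot\kappa u\kappa^{-1}$ is a scalar. In each of the degrees 1 and 2, it follows that $U+\kappa U\kappa^{-1}$ is a scalar. The map $\kappa$ acts on $\gr D$ by permuting coordinates and variables, so $c_{\kappa U\kappa^{-1}}=c_U$. Therefore $2c_U=0$, and $u\approx1$.
\end{proof}

From now on, $\zeta=e^{2\pi i/5}$. The next result explains the choice of the field $\F_5$.

\begin{prop}\label{prop:pentagon}
Let $\B^+=(\zeta^j)_{j\in\Z/5}$, $\B^-=(\zeta^{2j})_{j\in\Z/5}$ and $Q_j=\Z/5\setminus\{j\}$. There is no isometry $g:D(\B^+)\to D(\B^-)$ such that, for every $j$, the isometry $g_{Q_{j+1}}$ is close to a transport of $g_{Q_j}$.
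\end{prop}

\begin{proof}
Suppose that $g$ exists. Let $\sigma_+$ and $\sigma_-$ be the rotations by $\zeta$ and $\zeta^2$, which both induce $j\mapsto j+1$. Four vertices of a regular pentagon have cross ratio $(1+\sqrt5)/2$, which is neither harmonic nor equianharmonic. So their M\"obius symmetries form the Klein four-group. By Lemma \ref{lem:close}(3), we may therefore take all five transports along $\sigma_\pm$. Then Lemma \ref{lem:close}(1) gives $\sigma_-g\sigma_+^{-1}\approx g$, that is,
\begin{equation}\label{eq:conj}
g^{-1}\sigma_-g\equiv\lambda\sigma_+\pmod{I^3},\qquad\lambda\notin I.
\end{equation}

Let $R=\F_5[t]/(t-1)^3$. Since $t^5=1$ in $R$, there is a homomorphism $\Lambda\to R$ with $t_j\mapsto t$ for all $j$. Let $f$ be an endomorphism of $D(\B^\pm)$ that is semilinear for a rotation of the variables. Lift it to a finite free resolution. The lift becomes linear after tensoring with $R$; let $\tr f\in R$ be its alternating trace. By homotopy invariance, $\tr f$ depends neither on the lift nor on the resolution. In particular, it is unchanged by conjugation with $g$.

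If $f$ takes values in $I^3D$, then $\tr f=0$. To see this, use the resolution $\Lambda\to\Lambda^4$ from \eqref{eq:pres}, whose entries have order one. The lift can be chosen with entries in $I^3$ on $\Lambda^4$, and it then acts on $\Lambda$ by an element of $I^3$. So \eqref{eq:conj} gives
\begin{equation}\label{eq:tr}
\tr\sigma_+\cdot\tr\sigma_+^{-1}=\tr\sigma_-\cdot\tr\sigma_-^{-1}.
\end{equation}

The complement of the fifth roots of unity retracts equivariantly onto the graph with vertices $0,\infty$ whose edges are the five rays through the points $-\zeta^j$. The cochain complex $\Lambda^2\to\Lambda^5$ of this graph is another free resolution. The rotation by $\zeta^q$, for $q=1,2$, fixes no edge. On the two vertices it acts by powers of $t$. Their ratio is the monodromy of the loop formed by an edge and its image, which is $t^{\pm q}$. So the two sides of \eqref{eq:tr} are
\[(1+t^q)(1+t^{-q})=4+q^2(t-1)^2\]
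for $q=1$ and $q=2$. These are different elements of $R$, a contradiction.
\end{proof}

\subsection{Frames and moves}

Let $\A^+$ and $\A^-$ be irreducible arrangements in $\CP^d$, $d\geq2$, with the same matroid on $E$.

\begin{Def}
A \emph{frame} $J|Q$ consists of an independent flat $J$ with $d-1$ elements, and a set $Q$ of four further indices whose hyperplanes cut four distinct points on the line $\ell_J=\bigcap_{e\in J}H_e$. Two frames differ by a \emph{move} if one is obtained from the other, $J|Q$, in one of the following ways.
\begin{itemize}
\item[(I)] An index $y\in Q$ is replaced by an index $z\notin J\cup Q$, where $J\cup\{y,z\}$ is dependent.
\item[(II)] Indices $x\in J$ and $y\in Q$ are exchanged, where $(J\setminus x)\cup(Q\setminus y)$ is dependent.
\end{itemize}
\end{Def}

A move of type I renames a point. A move of type II is a perspectivity between two lines in the plane $\bigcap_{e\in J\setminus x}H_e$. Its center is the common point of the three lines cut by $Q\setminus y$. So each move gives a M\"obius map for each sign.

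Let $g:D(\A^+)\to D(\A^-)$ be an isometry and $J|Q$ a frame. Every subset of $J$ is a flat, and contraction creates no coloops. So Lemma \ref{lem:res} applies successively to the elements of $J$ and gives an isometry $g/J$. It does not depend on the order, because residues along normal crossing divisors anticommute. Put $g_{J|Q}=(g/J)_Q$.

\begin{prop}\label{prop:move}
If $J|Q$ and $J'|Q'$ differ by a move, then the transport of $g_{J|Q}$ along the move is close to $g_{J'|Q'}$.
\end{prop}

\begin{proof}
For type I, apply Lemma \ref{lem:close}(2) to $(g/J)_{Q\cup Q'}$.

For type II, we pass to $\A^\pm/(J\setminus x)$ and assume $d=2$. We omit the signs when possible. Put $S=Q\cup\{x\}=Q\cup Q'$ and $\Lambda=\Lambda_S$. Let $P$ be the common point of the three lines indexed by $Q\setminus y$. It lies neither on $H_x$ nor on $H_y$. The line $\ell_0$ joining $P$ to $H_x\cap H_y$ is not one of the five lines of $S$. Whether it belongs to $\A$ is determined by the matroid.

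Scale $\alpha_x$ and $\alpha_y$ so that $\ell_0=\{\alpha_x=\alpha_y\}$. The projection from $P$ and the function $\alpha_x/\alpha_y$ give an isomorphism
\[M'=M(\A|S)\setminus\ell_0\cong M(\B)\times M(\T).\]
Here $\B$ is the arrangement in the pencil at $P$, indexed by $S$, in which both $x$ and $y$ label $\ell_0$. The second factor is $\T=\{0,\infty,1\}$, with monodromies $t_x$, $t_y$, $(t_xt_y)^{-1}$. We define $D(\T)$ and $V(\T)$ with these coefficients; they have rank one and are the same for both signs. The local system on $M'$ is the external product of those on the factors.

The curve $\ell_0\cap M(\A|S)$ is a copy of $\C^*$ with monodromy $t_xt_y$. Put $\pi=t_xt_y-1$. The Gysin sequence reads
\begin{equation}\label{eq:gysin}
0\to H^2(M(\A|S);\Lambda)\to D(\B)\otimes D(\T)\to\Lambda/(\pi)\to0.
\end{equation}
So $V(\A|S)=V(\B)\otimes V(\T)$, with the product form up to sign. Hence $g_S=G\otimes1$ for a map $G:V(\B^+)\to V(\B^-)$ that preserves the form up to sign.

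\emph{Step 1: $G$ maps $D(\B^+)$ onto $D(\B^-)$.} Let $M_1=M'$ if $\ell_0$ belongs to $\A$, and $M_1=M(\A|S)$ otherwise. Let $\Gamma$ be the image of $H^2(M_1;\Lambda)$ in $V(\A|S)$. We obtain $M(\A)$ from $M_1$ by removing lines, each of which meets the five lines of $S$ in at least three points. The module $H^1$ of such a punctured line has a presentation as in \eqref{eq:pres} with two coprime entries, so it is torsion free. By the Gysin sequences, $H^2(M(\A);\Lambda)/H^2(M_1;\Lambda)$ is torsion free. Therefore $\Gamma$ is the intersection of $V(\A|S)$ with the image of $D(\A)$ in $D(\A)\otimes K_S$. It follows that $g_S(\Gamma^+)=\Gamma^-$.

Let $\p$ be a prime of height one in $\Lambda$, and put $\Delta=D(\B)_\p\otimes D(\T)_\p$. Since $D(\B)$ is reflexive, it suffices to show that $g_S(\Delta^+)=\Delta^-$ for every $\p$. If $M_1=M'$ or $\p\neq(\pi)$, then $\Delta=\Gamma_\p$ by \eqref{eq:gysin}, and we are done.

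In the remaining case, $\Gamma_\p$ has colength one in $\Delta$. By Lemmas \ref{lem:del} and \ref{lem:res}, each of $D(\B)_\p$ and $D(\T)_\p$ contains its dual lattice with colength one, namely as the kernel of the residue. Splitting off a vector with nonzero residue, we find an orthogonal basis of $D(\B)_\p$ whose self-pairings have $\pi$-orders $0$ and $-1$. A generator of $D(\T)_\p$ has self-pairing of order $-1$. So $\Delta$ has an orthogonal basis $f_1,f_2$ with self-pairings of orders $-1$ and $-2$.

By Lemma \ref{lem:inf}, $\pi$ kills $H^2_\infty(M(\A|S);\Lambda_\p)$. Thus the form has at most simple poles on $\Gamma_\p$, and $\Gamma_\p$ contains no vector $f_2+\lambda f_1$. Hence $\Gamma_\p$ has the basis $f_1,\pi f_2$, and $\Gamma_\p^\#=\pi\Delta$. Since $g_S$ respects dual lattices, it maps $\Delta^+$ onto $\Delta^-$.

\emph{Step 2: projection from $P$ identifies $g_{x|Q}$ with $G_Q$, and $g_{y|Q'}$ with $G_{Q'}$.} Let $\OO$ be the localization of $\Lambda$ at $(t_x-1)$. Since $Q$ spans, Lemma \ref{lem:del}(1) shows that $H^2(M(\A);\OO)=D(\A)\otimes\OO$ is free. So it embeds in $D(\A)\otimes K_S$. It contains $D(\B)\otimes f$, where $f\in D(\T)$ is chosen with residue $1$ at the point $0$. The residue along $H_x$ maps this module to $D(\A/x)\otimes K_Q$ and carries $g$ to $g/x$. It sends $z\otimes f$ to $\pm z|_{t_x=1}\in D(\B|Q)$. This proves the first assertion, and the second is symmetric.

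Lemma \ref{lem:close}(2), applied to $G$, now finishes the proof.
\end{proof}

\subsection{A criterion}

\begin{Def}
The pair $(\A^+,\A^-)$ is \emph{pentagonal} if there are a set $J$ and indices $e_j$, $j\in\Z/5$, with the following properties.
\begin{enumerate}
\item The five pairs $J|\{e_i:i\neq j\}$ are frames, and they are connected to one another by sequences of moves.
\item In suitable coordinates on $\ell_J$, the hyperplane $H_{e_j}$ cuts the point $\zeta^j$ in $\A^+$ and the point $\zeta^{2j}$ in $\A^-$.
\end{enumerate}
\end{Def}

Replacing $\A^-$ by its complex conjugate preserves these properties, because the coordinate can be inverted.

\begin{thm}\label{thm:crit}
Let $\A^\pm$ be irreducible arrangements of $n$ distinct hyperplanes with the same matroid. Assume that
\begin{itemize}
\item[(a)] the pair is pentagonal, and remains so when $\A^-$ is relabeled by any automorphism of the matroid;
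\item[(b)] $m(\{e\})\geq3$ for all $e$, and $m(S)\leq2$ whenever $2\leq|S|\leq n-2$.
\end{itemize}
Then $M(\A^+)$ and $M(\A^-)$ are not properly homotopy equivalent. In particular, $\A^+$ and $\A^-$ form a Zariski pair.
\end{thm}

\begin{proof}
Let $h:M(\A^+)\to M(\A^-)$ be a proper homotopy equivalence. The first integral homology of each complement is generated by the meridians $v_e$, with the single relation $\sum v_e=0$. So $h$ induces an automorphism of $\Lambda_E$ and a semilinear isomorphism of the modules $H^d_\infty(M(\A^\pm);\Lambda_E)$. By Lemma \ref{lem:inf} and (b), the primes of height one at which these modules have length at least 3 are exactly the $(t_e-1)$. Hence $h_*v_e=\pm v_{\phi(e)}$ for a permutation $\phi$. The relation between the $v_e$ forces all signs to agree. After conjugating $\A^-$ if necessary, they are positive.

By the Orlik--Solomon theorem \cite{OT}, a set $S$ containing $e$ is dependent if and only if the product of the classes $d\log(\alpha_f/\alpha_e)$, $f\in S\setminus e$, vanishes in ordinary cohomology. So $\phi$ is an automorphism of the matroid. By (a), we may relabel $\A^-$ and assume that $\phi$ is the identity.

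Now $h$ identifies the local systems and has degree $\pm1$. So it induces an isometry $g:D(\A^+)\to D(\A^-)$. By Proposition \ref{prop:move}, the isometry $(g/J)_{\{e_0,\dots,e_4\}}$ has the property excluded by Proposition \ref{prop:pentagon}.
\end{proof}

\section{Classification of the sizes of Zariski pairs}\label{sec:class}

For an essential arrangement of $n$ distinct hyperplanes in $\CP^d$, let $r=d+1$ be the rank and $c=n-r$ the corank. We distinguish three cases according to $r$ and $c$.

The forms $\alpha_e$ embed $\C^r$ as a subspace of $\C^E$. The coordinate functions on the annihilator of this subspace define the \emph{Gale dual}, which realizes the dual matroid. Duality exchanges $r$ with $c$, and deletion with contraction. The dependent $c$-subsets of the dual are the complements of the dependent $r$-subsets.

In the examples below, $\omega=\zeta$ for the sign $+$, and $\omega=\zeta^2$ for the sign $-$.

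\subsection{$\min(r,c)\geq4$}

\begin{eg}[Eight planes]\label{eg:G}
Put $\eta=\omega+\omega^{-1}=(-1\pm\sqrt5)/2$, so that $\eta^2+\eta=1$. Let $\G^\pm$ be defined in $\CP^3$ by
\begin{gather*}
\alpha_1=x,\qquad\alpha_2=y,\qquad\alpha_3=z,\qquad\alpha_4=w,\qquad\alpha_5=y-\eta z+(1+\eta)w,\\
\alpha_6=x+\eta z+w,\qquad\alpha_7=x+y+w,\qquad\alpha_8=x+y+z.
\end{gather*}
The $4\times4$ determinants that vanish are exactly those indexed by
\begin{equation}\label{eq:nine}
\mathsf{1238,\ 1247,\ 1346,\ 1578,\ 2345,\ 2367,\ 2568,\ 3478,\ 4567}.
\end{equation}
Each of the others equals $\pm\eta^j$ with $|j|\leq2$.
\end{eg}

\begin{lemma}\label{lem:G}
The pair $(\G^+,\G^-)$ is pentagonal. Every automorphism of its matroid is induced by a projective automorphism of $\G^-$.
\end{lemma}

\begin{proof}
Parametrize $H_3\cap H_5$ by $(-s:1+\eta:0:-1)$. The planes $2,6,1,7,8$ cut it at $s=\infty,-1,0,\eta,1+\eta$. The map $s\mapsto(s+1)/(1+\eta-s)$ permutes these values cyclically, in this order. Its matrix has $\mathrm{trace}^2/\det=2+\eta$, so its multipliers are $\omega^{\pm1}$. In a suitable coordinate, the five points are therefore $1,\omega,\dots,\omega^4$.

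The following chains connect the five frames. An equality denotes moves of type I. An arrow denotes a move of type II and is marked with the dependent set that it uses.
\begin{align*}
\fr{35}{1267}&=\fr{35}{1467}\mv{1346}\fr{37}{1456}=\fr{37}{1258}\mv{1238}\fr{35}{1278},\\
\fr{35}{1278}&=\fr{35}{1478}\mv{3478}\fr{13}{4578}=\fr{13}{2457}\mv{1247}\fr{15}{2347}\\
&\qquad\mv{2345}\fr{57}{1234}=\fr{57}{2368}\mv{2568}\fr{35}{2678},\\
\fr{35}{2678}&=\fr{35}{4678}\mv{3478}\fr{36}{4578}=\fr{36}{1258}\mv{1238}\fr{35}{1268},\\
\fr{35}{1678}&\mv{1578}\fr{56}{1378}=\fr{56}{1237}\mv{2367}\fr{16}{2357}=\fr{16}{2457}\\
&\qquad\mv{1247}\fr{15}{2467}\mv{4567}\fr{25}{1467}=\fr{25}{1378}\mv{1578}\fr{35}{1278}.
\end{align*}

The indices $2,3,4,7$ each lie in five of the sets \eqref{eq:nine}, and the other indices in four. So an automorphism preserves $\{2,3,4,7\}$. It is determined by its action there, because of the sets $\mathsf{1247}$, $\mathsf{2345}$, $\mathsf{2367}$, $\mathsf{3478}$. The sets that meet $\{2,3,4,7\}$ in two elements cut out the edges $23$, $34$, $47$ of a path. Hence the only possible nontrivial automorphism is $(1\,6)(2\,7)(3\,4)(5\,8)$. It is induced by the substitution
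\[(x,y,z,w)\mapsto(\alpha_6,\,-\alpha_7,\,-(1+\eta)w,\,-\eta z).\qedhere\]
\end{proof}

\begin{prop}\label{prop:four}
If $r,c\geq4$, there is a pair of rank $r$ and corank $c$ that satisfies the hypotheses of Theorem \ref{thm:crit}.
\end{prop}

\begin{proof}
The matroid of $\G^\pm$ is \emph{sparse paving}: two dependent sets whose size is the rank never differ by a single exchange. This property is self-dual. It implies that all smaller sets are independent, so adding a generic hyperplane creates no new dependent set of that size.

Add to $\G^\pm$ a set $X$ of $c-4$ generic planes, pass to the Gale dual, add a set $Y$ of $r-4$ generic hyperplanes, and dualize again. The resulting arrangements $\A^\pm$ have rank $r$ and corank $c$. Their dependent $r$-sets are the nine unions of $Y$ with a set in \eqref{eq:nine}, and $(\A^\pm/Y)|\{1,\dots,8\}=\G^\pm$.

All sets of size at most $r-2$ are independent flats. Adding $Y$ to $J$ in every frame of Lemma \ref{lem:G} thus shows that the pair is pentagonal. An index lies in $X$ if it belongs to none of the nine dependent $r$-sets, and in $Y$ if it belongs to all of them. So an automorphism preserves $X$ and $Y$ and induces an automorphism of the matroid of $\G^\pm$. Now (a) follows from Lemma \ref{lem:G}.

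Let $2\leq|S|\leq n-2$. The product $\beta(\A|S)\beta(\A/S)$ can be nonzero only if $S$ is a dependent proper flat. These flats are the nine dependent $r$-sets, and for them the product is 1. So $m(S)\leq2$.

Relaxing a circuit-hyperplane raises $\beta$ by one, and the uniform matroid of rank $r-1$ on $n-1$ elements has $\beta=\binom{n-3}{r-2}$. Hence
\[\beta(\A/e)=\binom{n-3}{r-2}-\#\{\text{dependent $r$-sets containing }e\}.\]
This is at least $10-5$ if $r=c=4$, and at least $15-9$ otherwise. In the same way $\beta(\A)=\binom{n-2}{r-1}-9>0$, so the arrangements are irreducible. This proves (b).
\end{proof}

\subsection{$\min(r,c)=3$ and $n\geq10$}

\begin{eg}[Falk--Sturmfels arrangements]\label{eg:FS}
We use the following model of the arrangements $FS^\pm$ of \cite{NY, Ye}. There are five \emph{sides}
\[H_j:\ \omega^{-j}x+\omega^jy+z=0,\qquad j\in\Z/5,\]
no three of which are concurrent. There are four \emph{axes} $x=\omega^my$, $m=1,2,3,4$, called $\mathsf{A,B,C,D}$. The point $H_i\cap H_j$ has $x/y=\omega^{i+j}$. So the points of multiplicity at least 3 are
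\[\mathsf{ABCD,\ A01,\ A24,\ B02,\ B34,\ C03,\ C12,\ D04,\ D13}.\]

An automorphism $\phi$ of the matroid fixes $H_0$, the only line with four triple points. For $j\neq0$, the only side that meets $H_j$ in a double point is $H_{-j}$. The axis through $H_0\cap H_j$ also passes through $H_{-j}\cap H_{2j}$. Hence $\phi(2j)=2\phi(j)$, and $\phi$ multiplies all indices $j$ and $m$ by a unit of $\Z/5$. Multiplication by $-1$ is induced by the projective map $x\leftrightarrow y$. Multiplication by $2$ exchanges $FS^+$ and $FS^-$ up to projective equivalence.
\end{eg}

\begin{prop}\label{prop:three}
If $\min(r,c)=3$ and $n\geq10$, there is a pair of rank $r$ and corank $c$ that satisfies the hypotheses of Theorem \ref{thm:crit}.
\end{prop}

\begin{proof}
Form $\A^\pm$ from $FS^\pm$ by adding a generic line through $H_1\cap H_4$, and then $n-10$ generic lines. These arrangements are irreducible, with one quadruple point and nine triple points. We treat them together with their Gale duals. The duals are irreducible arrangements of distinct hyperplanes in $\CP^{n-4}$, since no $n-2$ of the lines are concurrent.

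Consider the following chain of frames, written as in Lemma \ref{lem:G}:
\begin{align*}
\fr{1}{B023}&\mv{B02}\fr{3}{B012}=\fr{3}{0124}=\fr{3}{C124}\mv{C12}\fr{4}{C123}=\fr{4}{ABC1}\\
&\mv{ABC}\fr{1}{ABC4}=\fr{1}{B024}\mv{B02}\fr{4}{B012}=\fr{4}{0123}=\fr{4}{ABD1}\\
&\mv{ABD}\fr{1}{ABD4}=\fr{1}{B034}\mv{B34}\fr{0}{B134}=\fr{0}{1234}=\fr{0}{C124}\\
&\mv{C12}\fr{4}{C012}=\fr{4}{ACD1}\mv{ACD}\fr{1}{ACD4}=\fr{1}{0234}=\fr{1}{C034}\\
&\mv{C03}\fr{4}{C013}=\fr{4}{BCD1}\mv{BCD}\fr{1}{BCD4}=\fr{1}{B234}\\
&\mv{B34}\fr{2}{B134}=\fr{2}{0134}.
\end{align*}
On $H_1$, the lines $\mathsf{4,A,B,C,D}$ cut the points $x/y=1,\omega,\dots,\omega^4$. Since $\fr{1}{ABCD}=\fr{1}{B023}$, the chain shows that $(\A^+,\A^-)$ is pentagonal.

We now dualize the chain. None of its frames $j|Q$, including those within the equalities, needs all four axes. So $Q\cup\{j\}$ spans and is a union of circuits. Its complement $J^*$ is therefore an independent flat of the dual. As the uniform matroid of rank 2 on four elements is self-dual, $J^*|Q$ is a frame of the dual. Taking complements of dependent sets exchanges moves of types I and II.

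The chain contains the five frames formed by sides alone. Their duals are the five frames on the line $\ell_{E\setminus\Z/5}$ with indices in $\Z/5$. This line is the space of linear relations between the five sides, which are the vectors $(u\omega^{2j}+v\omega^{3j})_j$. The $j$-th coordinate vanishes at $-u/v=\omega^j$. So the dual pair is pentagonal as well.

Each line of $FS^\pm$ contains at least three points of multiplicity at least 3, and each added line at most one. So an automorphism preserves $FS^\pm$ and the pair $\{H_1,H_4\}$. By Example \ref{eg:FS}, it acts on $FS^-$ as multiplication by $\pm1$, and thus by a projective map. Both pentagons above depend only on the sub-arrangement $FS^\pm$. This proves (a) for both pairs.

For $2\leq|S|\leq n-2$, the number $m(S)$ is the same for $\A^\pm$ and their duals. It is 1 or 2 if $S$ or $S^c$ is a triple or quadruple point, respectively, and 0 otherwise. Every line of $\A^\pm$ contains at least five intersection points, so $\beta(\A/e)\geq3$. For the duals, $m(\{e\})$ is the invariant $\beta$ of the $n-1$ lines other than $H_e$. If their intersection points have multiplicities $\mu_p$, it equals
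\[\binom{n-3}{2}-\sum_p\binom{\mu_p-1}{2}\geq21-3-9.\]
This proves (b).
\end{proof}

\subsection{$\min(r,c)\leq2$, or $\min(r,c)=3$ and $n\leq9$}

Here we rely on the known classification of moduli spaces of ordered line arrangements.

\begin{thm}[\cite{NY, Ye}]\label{thm:Ye}
An arrangement of at most 8 lines has an irreducible moduli space unless it is a MacLane arrangement. An arrangement of 9 lines has an irreducible moduli space unless it contains a MacLane arrangement, is a Falk--Sturmfels arrangement, or is one of the arrangements $\A^{\pm\sqrt{-1}}$ of Nazir and Yoshinaga. The moduli spaces of the MacLane arrangements and of $\A^{\pm\sqrt{-1}}$ each consist of two complex conjugate points. That of the Falk--Sturmfels arrangements is $\{FS^+,FS^-\}$.
\end{thm}

\begin{prop}\label{prop:none}
If $\min(r,c)\leq2$, or if $\min(r,c)=3$ and $n\leq9$, then lattice isomorphic arrangements of rank $r$ and corank $c$ have diffeomorphic complements.
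\end{prop}

\begin{proof}
Consider the space of all subspaces of $\C^E$ with the given matroid. By Randell's theorem \cite{Ra}, the diffeomorphism type of the complement is constant on each of its connected components. So it suffices to show that complex conjugation and the automorphisms of the matroid act transitively on the components.

This property is preserved by Gale duality. We may thus assume that the rank is at most 2, or that it is 3 and $n\leq9$, provided that we allow loops and parallel elements. Removing these elements changes the space only by a torus factor. In rank at most 2 the space is connected.

In rank 3 we apply Theorem \ref{thm:Ye}. Over a fixed MacLane arrangement, a ninth line with prescribed incidences varies in a Zariski open subset of a projective space. So in every case there is either one component or two conjugate components, except for the Falk--Sturmfels matroid. In that case no element was removed, as $n\leq9$, and an automorphism exchanges the two components by Example \ref{eg:FS}.
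\end{proof}

\subsection{Classification and applications}

The three cases together give the main result.

\begin{thm}\label{thm:main}
Let $n\geq d+1$, and let $N(d)$ be given by \eqref{eq:N}.
\begin{enumerate}
\item If $d\leq1$ or $n<N(d)$, then lattice isomorphic essential arrangements of $n$ hyperplanes in $\CP^d$ have diffeomorphic complements.
\item If $d\geq2$ and $n\geq N(d)$, then there is a Zariski pair of essential irreducible arrangements of $n$ hyperplanes in $\CP^d$. It can be chosen so that the complements are not even properly homotopy equivalent.
\end{enumerate}
\end{thm}

\begin{proof}
The conditions $d\geq2$ and $n\geq N(d)$ hold exactly when $\min(r,c)\geq4$, or $\min(r,c)=3$ and $n\geq10$. So (1) is Proposition \ref{prop:none}, and (2) follows from Theorem \ref{thm:crit} and Propositions \ref{prop:four} and \ref{prop:three}.
\end{proof}

\begin{cor}
The least number of hyperplanes in a Zariski pair, over all dimensions, is 8. It is attained by the real arrangements $\G^+$ and $\G^-$ of Example \ref{eg:G}, which are conjugate over $\mathbb{Q}(\sqrt5)$.
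\end{cor}

In all our pairs with $d\geq3$, any three hyperplanes are independent. A generic plane section then has only double points, so both fundamental groups are $\Z^{n-1}$. Our argument uses cohomology with compact supports, and it does not decide whether $M(\G^+)$ and $M(\G^-)$ are homotopy equivalent.

\end{document}
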